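\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\YY}{\mathbb{Y}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\title{Self-Similar Blowup for the 3D Compressible Navier--Stokes--Korteweg Equations up to the Threshold of Zero Bulk Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct finite-time singularities for the three-dimensional Navier--Stokes--Korteweg system with pressure $\rho^\gamma/\gamma$ and coefficients
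\[
\mu(\rho)=\nu\rho^\alpha,\qquad \lambda(\rho)=2\nu(\alpha-1)\rho^\alpha,\qquad \kappa(\rho)=\varepsilon^2\alpha^2\rho^{2\alpha-3}.
\]
Gu and Huang obtained implosion in a range $1<\gamma<1+\frac2{\sqrt3}$, $\alpha<\alpha^*(\gamma)<\frac12$, by perturbing an Euler flow. We show that blowup reaches the exponent $\alpha=\frac23$ at which the bulk viscosity changes sign. It occurs for \emph{every} $\gamma\ge1$ when $\alpha$ is slightly below $\frac23$. It also occurs for every $\alpha\in(0,\frac23)$ outside a discrete set when $\gamma\ge1$ is close to $1$. The constants $\nu,\varepsilon>0$ are arbitrary, the data are smooth, and the density stays away from vacuum. Both the density and the physical velocity become unbounded.

The singularities are not Euler implosions. They are self-similar collapses driven by capillarity, in which viscosity acts at leading order and the pressure is negligible. They persist when $\lambda$ is changed so that the bulk viscosity is nonnegative. This gives, for every $\gamma\ge1$, Korteweg fluids that dissipate energy and blow up from data of arbitrarily small energy.
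\end{abstract}

\tableofcontents

\section{Introduction}
We consider the Navier--Stokes--Korteweg system in $\R^3$,
\begin{equation}\label{NSK}
\begin{cases}
\rho_t+\diver(\rho u)=0,\\
(\rho u)_t+\diver(\rho u\otimes u)+\nabla P=\diver(2\mu\mathbf Du)+\nabla(\lambda\diver u)+\diver\mathbf K,
\end{cases}
\end{equation}
with data $(\rho_0,u_0)$ and far-field state $(\rho_*,0)$, where $\rho_*>0$. Here $P=\rho^\gamma/\gamma$ with $\gamma\ge1$, $\mathbf Du$ is the symmetric part of $\nabla u$, and
\[
\diver\mathbf K=\rho\nabla\Big(\kappa(\rho)\Delta\rho+\tfrac12\kappa'(\rho)|\nabla\rho|^2\Big)
\]
is the capillary force of Korteweg and Dunn--Serrin \cite{DS}. We take
\begin{equation}\label{coef}
\mu=\nu\rho^\alpha,\qquad \lambda=\lambda_0\rho^\alpha,\qquad \kappa=\varepsilon^2\alpha^2\rho^{2\alpha-3},\qquad \nu,\varepsilon>0,\quad\lambda_0>-2\nu .
\end{equation}
The case of main interest is the Bresch--Desjardins relation \cite{BDL},
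\begin{equation}\label{BD}
\lambda_0=2\nu(\alpha-1).
\end{equation}
The bulk viscosity $\lambda+\frac23\mu$ then has the sign of $\alpha-\frac23$.

Under \eqref{BD}, and for $\nu\ge\varepsilon$, an effective velocity turns \eqref{NSK} into a second-order parabolic system. This has led to global strong solutions for large data without symmetry. The case $\alpha=1$, $\nu=\varepsilon$, $\gamma<\frac83$ is due to Huang--Meng--Zhang \cite{HMZ} and Huang--Gu--Lei \cite{HGL}. The range $0.778\ldots<\alpha<1$, $\gamma<\frac{15\alpha-7}3$ is treated, under a relation between $\nu$ and $\varepsilon$, by Gu--Huang--Meng--Zhou \cite{GHMZ} and Huang--Lei--Zhou \cite{HLZ}.

On the side of singularities, Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} found smooth imploding Euler flows and transferred them to the Navier--Stokes equations with constant viscosity. See \cite{BCG,SWWZ,CGSS} for further adiabatic exponents and for non-radial data, and Chen--Liu--Zhu \cite{CLZ} for density-dependent viscosity. The work closest to ours is that of Gu--Huang \cite{GH}. They carried this construction over to \eqref{NSK}--\eqref{BD} for $1<\gamma<1+\frac2{\sqrt3}$ and $\alpha$ below an explicit number $\alpha^*(\gamma)<\frac12$. For instance, $\alpha^*(\frac75)\approx0.15$ and $\alpha^*(\frac53)\approx0.09$. The bound $\alpha^*$ is built into the method, since above it viscosity and capillarity are no longer negligible along these Euler profiles.

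Two recent results concern limiting cases of \eqref{NSK}. For $\varepsilon=0$, Li--Wu \cite{LW} show that radial solutions are global under \eqref{BD} if $\frac23\le\alpha\le1$ and $1\le\gamma\le6\alpha-3$. They also show that vacuum can form from $H^3$ data if $\lambda_0/\nu$ is large. For $\nu=\lambda_0=0$ and $\alpha=1$, the system is the hydrodynamic form of the defocusing Schr\"odinger equation. For this equation Buck--Carballeira--G\'omez-Serrano--Shi \cite{BCGS} gave a computer-assisted proof of self-similar blowup in $\R^3$ at $\gamma=14$.

Gu and Huang ask what happens for the exponents $\alpha$ left between their theorem and the global existence theory. We show that singularities form up to $\alpha=\frac23$, for every pressure exponent. The mechanism is the following. Under a dilation by a factor $r$ that preserves mass, the capillary energy $\int\kappa|\nabla\rho|^2$ is multiplied by $r^{4-6\alpha}$. So capillarity favors concentration exactly when $\alpha<\frac23$, and we show that it can drive a collapse in which the pressure plays no role.

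\subsection{Equations for the Logarithmic Density}
Throughout the paper we write
\[
\theta=1-\alpha,\qquad L=2\nu+\lambda_0>0,\qquad \kappa_0=\varepsilon^2\alpha^2,\qquad \mathbb L=\nu\Delta+(\nu+\lambda_0)\nabla\diver .
\]
For $\sigma=\log\rho$, system \eqref{NSK} becomes
\begin{equation}\label{log}
\begin{cases}
\sigma_t+u\cdot\nabla\sigma+\diver u=0,\\[1mm]
u_t+u\cdot\nabla u+e^{(\gamma-1)\sigma}\nabla\sigma
=e^{-\theta\sigma}\big[\mathbb Lu+\alpha(2\nu\mathbf Du+\lambda_0\diver u\,\mathbb I)\nabla\sigma\big]\\
\hspace{43mm}+\kappa_0\nabla\big[e^{-2\theta\sigma}\big(\Delta\sigma+(\alpha-\frac12)|\nabla\sigma|^2\big)\big].
\end{cases}
\end{equation}
The \emph{pressureless system} is \eqref{log} without the term $e^{(\gamma-1)\sigma}\nabla\sigma$.

\subsection{Self-similar Analysis}
We look for radial solutions of the pressureless system of the form
\begin{equation}\label{ansatz}
\rho=\frac{R(y)}{(T-t)^{k}},\qquad u=\frac{U(y)}{(T-t)^{1-b}}\frac{x}{|x|},\qquad y=\frac{|x|}{(T-t)^b},\qquad b=\frac{1+\theta k}2 .
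\end{equation}
The exponent $k$ is not fixed by scaling and has to be found. Put $S=R'/R$, write $\diver f=f'+2f/y$, and let
\[
\Omega=-\kappa_0R^{-2\theta}\big(\diver S+(\alpha-\tfrac12)S^2\big)
\]
be the capillary chemical potential. The momentum equation reads
\[
(1-b)U+(U+by)U'+\Omega'=\big(LR^{-\theta}\diver U\big)'+R^{-\theta}S\big(L\diver U-4\nu\alpha U/y\big).
\]
We collect the exact derivatives in a Bernoulli function $Z$, defined by
\begin{equation}\label{Zdef}
\Omega=Z+LR^{-\theta}\diver U-\tfrac12U^2-byU .
\end{equation}
This gives a first-order system for $(R,S,U,Z)$, namely $R'=RS$ and
\begin{equation}\label{ODE}
\begin{cases}
\diver U=-k-(U+by)S,\\
\kappa_0\big(\diver S+(\alpha-\frac12)S^2\big)=-R^{2\theta}\Omega,\\
Z'=R^{-\theta}S\big(L\diver U-4\nu\alpha U/y\big)+\theta kU .
\end{cases}
\end{equation}
A \emph{profile of exponent $k$} is a solution of \eqref{ODE} on $(0,\infty)$, with $R>0$, that has two further properties. First, $R(|y|)$ and $U(|y|)y/|y|$ are smooth on $\R^3$. Second,
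\begin{equation}\label{far}
R(y)=y^{-k/b}R_\infty(y^{-1/b}),\qquad U(y)=y^{1-1/b}U_\infty(y^{-1/b}),
\end{equation}
where $R_\infty$ and $U_\infty$ are smooth up to $0$ and $R_\infty(0)>0$. Condition \eqref{far} says that \eqref{ansatz} is smooth up to time $T$ away from $x=0$.

\subsection{Main Results}
\begin{theorem}\label{main}
Fix $\nu,\varepsilon,\rho_*>0$. There are a number $\alpha_0<\frac23$, a number $\gamma_0>1$, and exceptional sets $\mathcal J$, $\mathcal J_\alpha$, as described below, for which the conclusion holds in each of the following regimes.

\smallskip
\noindent$(\mathrm P_1)$ The exponent $\gamma\ge1$ is arbitrary, $\lambda_0$ is given by \eqref{BD} or is a fixed number greater than $-\nu$, and
\[
\alpha_0<\alpha<\tfrac23 .
\]
Here $\alpha_0$ depends on $\gamma,\nu,\varepsilon$ and on the choice of $\lambda_0$.

\smallskip
\noindent$(\mathrm P_2)$ The parameters satisfy
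\[
\alpha\in(0,\tfrac23)\setminus\mathcal J,\qquad \lambda_0\in(-2\nu,\infty)\setminus\mathcal J_\alpha,\qquad 1\le\gamma<\gamma_0 .
\]
Here $\gamma_0$ depends on $\alpha,\lambda_0,\nu,\varepsilon$. The sets $\mathcal J$ and $\mathcal J_\alpha$ have no accumulation points in the respective open intervals, $\frac12\notin\mathcal J$, and $\mathcal J_\alpha$ does not contain the value \eqref{BD}.

\smallskip
In either regime there exist a profile $(R,U)$ of exponent $k\in(0,\frac1{\gamma-\alpha})$, a time $T>0$, and radial data with $\rho_0-\rho_*,\,u_0\in H^\infty(\R^3)$ such that the solution of \eqref{NSK}--\eqref{coef} is smooth on $[0,T)\times\R^3$ and
\begin{equation}\label{rates}
\inf_{[0,T)\times\R^3}\rho>0,\qquad \|\rho(t)\|_{L^\infty}\sim(T-t)^{-k},\qquad \|u(t)\|_{L^\infty}\sim(T-t)^{b-1},
\end{equation}
where $\frac12<b<1$. Moreover, as $t\to T^-$ and locally uniformly in $y\in\R^3$,
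\begin{equation}\label{conv}
\begin{aligned}
(T-t)^k\rho\big(t,(T-t)^by\big)&\to R(|y|),\\
(T-t)^{1-b}u\big(t,(T-t)^by\big)&\to U(|y|)\,y/|y| .
\end{aligned}
\end{equation}
\end{theorem}

\begin{remark}
By $(\mathrm P_1)$, there are no $\gamma\ge1$ and $\nu,\varepsilon>0$ for which large-data global regularity for \eqref{NSK}--\eqref{BD} holds on an interval $\alpha_1<\alpha\le1$ with $\alpha_1<\frac23$. In this regime $k\sim(\frac23-\alpha)^{5/2}$. The density therefore grows slowly, while the velocity grows almost at the rate $(T-t)^{-1/2}$. Note that \eqref{rates} concerns the physical velocity, whose blowup is left open for the solutions of \cite{GH}.
\end{remark}

\begin{remark}
Symmetry of the data is not essential. For each integer $K\ge4$, \eqref{rates} and \eqref{conv} hold for all data $(\log(\rho_0/\rho_*),u_0)$ in a Lipschitz submanifold of finite codimension of $H^{K+1}\times H^K$; see Proposition~\ref{nonlinear}.
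\end{remark}

\begin{remark}
We do not treat pairs with $\alpha$ far from $\frac23$ and $\gamma$ far from $1$, and we do not know whether the exceptional sets are empty. We prove nothing for $\alpha\ge\frac23$.
\end{remark}

Negative bulk viscosity is not needed for these singularities. Let $\Pi$ be defined by $\Pi''=P'/\rho$ and $\Pi(\rho_*)=\Pi'(\rho_*)=0$.

\begin{corollary}[Blowup with nonnegative bulk viscosity]\label{cor}
Let $\gamma\ge1$, $\nu,\varepsilon,\rho_*>0$ and $\lambda_0\ge-\frac23\nu$. For all $\alpha<\frac23$ close enough to $\frac23$, system \eqref{NSK}--\eqref{coef} has smooth solutions that satisfy \eqref{rates} and whose energy
\[
\int_{\R^3}\Big(\tfrac12\rho|u|^2+\tfrac12\kappa(\rho)|\nabla\rho|^2+\Pi(\rho)\Big)dx
\]
is nonincreasing and arbitrarily small.
\end{corollary}

\section{Notation and Sketch of the Proof}
\subsection{Notation and conventions}
We write $f\lesssim g$ if $f\le Cg$, and $f\sim g$ if also $g\lesssim f$. We set $\langle y\rangle=(1+|y|^2)^{1/2}$ and $H^\infty=\bigcap_jH^j$. Pairs are treated as column vectors when a matrix acts on them. The matrix
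\begin{equation}\label{Bdef}
\B=\frac12\begin{pmatrix}L/\kappa_0&1/\kappa_0\\-1&0\end{pmatrix}
\end{equation}
has positive trace and determinant, so its eigenvalues have positive real parts.

\subsection{Sketch of the Proof}
For $\alpha>\frac12$ put $\psi=R^{\alpha-1/2}$. The second equation of \eqref{ODE} is then a Lane--Emden equation,
\begin{equation}\label{LE}
\kappa_0(p+1)\Delta\psi+\Omega\psi^p=0,\qquad p+1=\frac1{\alpha-\frac12},
\end{equation}
and $\alpha=\frac23$ corresponds to the Sobolev exponent $p=5$. The proof has three parts.
\begin{itemize}
\item For $(\mathrm P_1)$, the profile is a small dense droplet, close to the Aubin--Talenti bubble, which loses mass to an almost constant background. Three balances determine it. A Pohozaev identity fixes the density contrast. The viscous resistance to the outflow fixes the size of the droplet. The response of the background fixes $k$. The picture resembles the dissolution of small grains in Lifshitz--Slyozov theory \cite{LS}. Our use of the Pohozaev identity near $p=5$ follows Atkinson--Peletier \cite{AP}. Self-similar profiles close to a soliton are known for the slightly supercritical focusing Schr\"odinger equation \cite{BMR}.

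\item For $(\mathrm P_2)$, we use the singular steady state $\rho=|x|^{-1/\theta}$, $u=0$ of the pressureless system, which has the form \eqref{ansatz} with $k=1/\theta$. Smooth steady states spiral around it, and this yields a sequence of profiles. The same device is classical for the supercritical heat equation \cite{JL,BQ,CRS}. The additional point here is to obtain $k<1/\theta$, which is what makes the pressure negligible.

\item Finally, any profile with $0<k<1/(\gamma-\alpha)$ survives the addition of the pressure and a cutoff at infinity. As in \cite{MRRS,BCG,GH}, the linearized operator becomes dissipative after a localized damping is added. We remove the damping by a Laplace transform in self-similar time, in the manner of Kondrat'ev \cite{Ko}, and conclude by contraction.
\end{itemize}
Section~3 constructs the profiles and Section~4 contains the stability analysis. Section~5 proves the main results. The Appendix collects facts on singular ordinary differential equations.

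\section{Construction of the Self-Similar Profiles}
\subsection{Solutions Regular at the Origin and at Infinity}
The two lemmas of this subsection are proved in the Appendix.

\begin{lemma}\label{origin}
Given $R(0)>0$ and $Z(0)\in\R$, system \eqref{ODE} has a unique solution near $y=0$ for which $R$, $Z$, $S/y$ and $U/y$ are analytic in $y^2$. It depends analytically on the data and on the parameters.
\end{lemma}

System \eqref{ODE} is autonomous in the variables
\[
w=y^2R^\theta,\qquad X=(X_1,X_2,X_3)=\big(yS,\ y^2R^{2\theta}Z,\ U/y\big).
\]
Let a dot denote $y\,d/dy$, and put $q=\diver U=-k-(X_3+b)X_1$. Then
\begin{equation}\label{aut}
\begin{cases}
\dot w=(2+\theta X_1)w,\\
\kappa_0\dot X_1=-\kappa_0\big(X_1+(\alpha-\frac12)X_1^2\big)-X_2-Lwq+w^2(\frac12X_3^2+bX_3),\\
\dot X_2=2(1+\theta X_1)X_2+wX_1(Lq-4\nu\alpha X_3)+\theta kw^2X_3,\\
\dot X_3=q-3X_3 .
\end{cases}
\end{equation}
For large $w$ we use
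\[
z=1/w,\qquad \zeta=X_2/w=R^\theta Z,\qquad Y=\big(X_1+k/b,\ wX_3-\zeta/b\big).
\]
We have $X_3=z(Y_2+\zeta/b)$, $q=-bY_1-X_1X_3$ and $2-\theta k/b=1/b$. Hence \eqref{aut} takes the form
\begin{equation}\label{farsys}
\dot z=-\big(\tfrac1b+\theta Y_1\big)z,\qquad z\dot Y=2b\,\B Y+zH_1,\qquad \dot\zeta=Y\cdot H_2+zH_3,
\end{equation}
where the $H_i$ are polynomials in $(z,\zeta,Y)$.

\begin{lemma}\label{infty}
Let $b>0$ and $\zeta_\infty\in\R$, and take $z$ as the independent variable. On some interval $(0,z_1]$, system \eqref{farsys} has a unique solution with $Y=O(z)$ and $\zeta\to\zeta_\infty$ as $z\to0$. The pair $(Y/z,\zeta)$ depends analytically on $(\zeta_\infty,k,\alpha,\lambda_0)$ in the supremum norm, and the linearized system has the same uniqueness property. The corresponding solutions of \eqref{ODE} satisfy \eqref{far}.
\end{lemma}

We call these \emph{outer solutions}. They are continued to larger $z$ by a regular equation. Analytic dependence therefore persists on any bounded $z$-interval on whose closure a reference solution exists with $2+\theta X_1>0$. A solution from Lemma~\ref{origin} that continues to an outer solution is a profile.

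\subsection{Profiles near the Threshold}
\begin{proposition}\label{propA}
Let $\lambda_0$ be given by \eqref{BD}, or be a fixed number greater than $-\nu$. For all $\alpha<\frac23$ close to $\frac23$ there is a profile of exponent $k=(c_0+o(1))(\frac23-\alpha)^{5/2}$, where $c_0>0$.
\end{proposition}

In this subsection $p$ and $\psi$ are as in \eqref{LE}, and
\[
\delta=\frac\pi{32}(p-5)=\Big(\frac{9\pi}8+o(1)\Big)\Big(\frac23-\alpha\Big).
\]
The symbol $o(1)$ refers to $\delta\to0^+$ and is uniform in the shooting parameters introduced below. In limits, and in constants marked with a star, $L$, $\kappa_0$ and $\B$ take their values at $\alpha=\frac23$. In both cases of the proposition $L>\nu$ at that value.

\paragraph{The outer condition.}
For $\zeta_\infty=k=0$ the outer solutions are the constant states. Linearize \eqref{ODE} at $R=1$, $k=0$. Then $Z$ is constant and
\begin{equation}\label{lin}
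\diver(S,U)=y\,\B(S,U)+\mathbf c(Z,k),\qquad \mathbf c(Z,k)=\Big(\frac{Lk-Z}{\kappa_0},\,-k\Big).
\end{equation}
The first variation of the outer solutions in the direction $(\zeta_\infty,k)$ solves \eqref{lin} with $Z=\zeta_\infty$ and $S,U=O(1/y)$. This determines it, because the nonzero homogeneous solutions $y^{-2}e^{\B y^2/2}\mathbf v$ grow.

Fix $y_0>0$. By the implicit function theorem, $Z(y_0)$ can replace $\zeta_\infty$ as a parameter. Thus there is a $C^1$ map $\mathcal G$, defined near $(1,0,0)$, such that a solution of \eqref{ODE} is an outer solution on $[y_0,\infty)$ provided that
\begin{equation}\label{match}
y_0^2\,(S,U)(y_0)=\mathcal G\big(R(y_0),Z(y_0),k\big).
\end{equation}
As $(R,Z,k,\alpha)\to(1,0,0,\frac23)$,
\begin{equation}\label{G}
\mathcal G(R,Z,k)=-e^{\B y_0^2/2}\int_{y_0}^\infty y^2e^{-\B y^2/2}\,dy\ \mathbf c(Z,k)+o(|Z|+|k|).
\end{equation}

\paragraph{Choice of the parameters.}
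Define $(\hat Z_*,\hat k_*)$ and $a_*>0$ by
\begin{equation}\label{stars}
\mathbf c(\hat Z_*,\hat k_*)=\sqrt{2/\pi}\;\B^{3/2}(6,0),\qquad a_*^2=\frac{3360\,\kappa_0}{\pi(L-\nu)} .
\end{equation}
The formula $\B^{1/2}=(\B+\sqrt{\det\B}\,\mathbb I)/(\operatorname{tr}\B+2\sqrt{\det\B})^{1/2}$ gives
\[
\hat k_*=\frac{3(L+\sqrt{\kappa_0})}{\sqrt{\pi\kappa_0(L+2\sqrt{\kappa_0})}}>0 .
\]
Put $M_0=|\hat Z_*|+1$. The shooting parameters are
\[
(a,\hat k)\in\mathcal R=[\tfrac12a_*,2a_*]\times[\tfrac12\hat k_*,2\hat k_*],\qquad A=a\delta^{5/2},\qquad k=\hat kA .
\]
We take the solution of Lemma~\ref{origin} with
\begin{equation}\label{data}
\psi(0)=\delta^{-1},\qquad \Omega(0)=\Omega_0:=3\kappa_0(p+1)\delta^{p-3}A^{-2}=(18\kappa_0a^{-2}+o(1))\,\delta^{-3}.
\end{equation}

Set $s=y/A$, $V=U/A$ and $\Sigma=AS$. With primes and $\diver$ now referring to $s$, we have $\Sigma=(p+1)\psi'/\psi$, and \eqref{ODE} gives
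\begin{align}
&(s^2RV)'=-s^2R(k+bs\Sigma),\qquad \diver V=-k-(V+bs)\Sigma,\label{eqV}\\
&Z'=R^{-\theta}\Sigma\,(L\diver V-4\nu\alpha V/s)+\theta kA^2V,\label{eqZ}\\
&\kappa_0(p+1)(s^2\psi')'=-A^2s^2(Z+\Omega_1)\psi^p,\label{eqpsi}
\end{align}
where $\Omega_1=LR^{-\theta}\diver V-A^2(\frac12V^2+bsV)$. We work on $[0,s_0]$ with $s_0=y_0/A$, and use the functions
\[
m=(s^2+\delta^2)^{1/2},\qquad \Psi=1+\frac1m,\qquad \Theta=\delta^{-3}s^{-4}+s^{-1}.
\]
To obtain a solution on $[0,s_0]$ for all parameters, we modify the system. For $s\ge1$, and in \eqref{eqpsi} only, we replace $Z$ by the nearest point of the interval $[-M_1\Theta,M_1\Theta]$.

\begin{lemma}[Shape of the droplet]\label{shape}
One can fix $M_1$ and $y_0$ so that the following holds for small $\delta$. The solution of the modified system exists on $[0,s_0]$, depends continuously on $(a,\hat k)\in\mathcal R$, and satisfies
\begin{equation}\label{shapeest}
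\psi=(1+o(1))\Psi,\qquad m^2|\psi'-\Psi'|\le o(1)+CA^2s^2
\end{equation}
uniformly on $[0,s_0]$. If $|Z(s_0)|\le M_0A$, it solves the unmodified system.
\end{lemma}

\begin{proof}
We use a bootstrap argument. Assume that on an interval $[0,s_1]\subset[0,s_0]$
\begin{equation}\label{boot}
\tfrac12\Psi\le\psi\le2\Psi,\qquad m^2|\psi'|\le2 .
\end{equation}
All estimates below hold on $[0,s_1]$ and are uniform in $s_1$.

\smallskip
\noindent\textbf{1. Bounds for $V$ and $Z$.}
Since $p-5=O(\delta)$, \eqref{boot} gives $\psi^{p-5}=1+o(1)$. Hence
\[
R\sim\Psi^6,\qquad R^{-\theta}\sim\Psi^{-2},\qquad |\Sigma|\lesssim\frac1{m(1+m)} .
\]
We require $y_0\le\min\{1,1/(2\hat k_*)\}$, so that $A\le1/s$ and $k\le1/s$ for $s\le s_0$. Also $A^2\le\delta^3$ for small $\delta$. Integrating \eqref{eqV} bounds $|s^2RV|$ by $C\delta^{-3}s^3m^{-3}$ for $s\le1$, and by $C(\delta^{-3}+s^2)$ for $s\ge1$. We substitute this into the formulas for $\diver V$, $Z'$ and $\Omega_1$. For $s\le1$ we get
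\begin{equation}\label{small}
\frac{|V|}s+|\diver V|\le C_0\delta^{-3}m^3,\qquad |Z'|\le C_0\delta^{-3}m^4,\qquad|\Omega_1|\le C_0\delta^{-3}m^5 .
\end{equation}
For $s\ge1$ we get
\begin{equation}\label{large}
\begin{gathered}
|V|\le C_0(\delta^{-3}s^{-2}+1),\qquad |\diver V|+|\Omega_1|\le C_0\Theta,\\
|Z'|\le C_0(\delta^{-3}s^{-5}+s^{-3}).
\end{gathered}
\end{equation}
Equation \eqref{eqpsi} was not used, and $C_0$ is independent of $M_1$ and $y_0$. Fix $M_1=M_0+C_0$.

\smallskip
\noindent\textbf{2. The region $s\le1$.}
Let $\xi=s/\delta$ and $v(\xi)=\delta\psi$. In this step primes refer to $\xi$. By \eqref{data} and \eqref{small},
\[
v''+\frac2\xi v'+\mathcal Kv^p=0,\qquad v(0)=1,\qquad \mathcal K=\frac{3\Omega}{\Omega_0}=3+O(\delta^5\langle\xi\rangle^5).
\]
Therefore $v$ converges in $C^1$, on bounded intervals, to $Q=(1+\xi^2)^{-1/2}$. By \eqref{boot}, $v+\xi|v'|\lesssim\langle\xi\rangle^{-1}$ for $\xi\le1/\delta$. Fix a large number $\xi_1$. Integrating the equation from $\xi_1$ gives
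\begin{equation}\label{flux}
\xi^2v'=-1+O(\xi_1^{-2})+o(1)\qquad\text{for }\xi_1\le\xi\le1/\delta .
\end{equation}
The Pohozaev function $\mathcal P=\xi^2v'(\xi v)'+\frac6{p+1}\xi^3v^{p+1}$ vanishes at $0$ and satisfies
\[
\mathcal P'=-\frac{3(p-5)}{p+1}\,\xi^2v^{p+1}+(3-\mathcal K)\,\xi^2v^p(v+2\xi v').
\]
The last term is $O(\delta^5\langle\xi\rangle)$, so its integral is $O(\delta^3)$. Since $\int_0^\infty\xi^2Q^6\,d\xi=\pi/16$, the definition of $\delta$ gives
\[
\mathcal P=-\delta\big(1+O(\xi_1^{-3})+o(1)\big)\qquad\text{for }\xi_1\le\xi\le1/\delta .
\]
With \eqref{flux} this yields $(\xi v)'=\delta(1+O(\xi_1^{-2})+o(1))+O(\xi^{-3})$. Integrating from $\xi_1$,
\[
\xi v=(1+\delta\xi)\big(1+O(\xi_1^{-2})+o(1)\big).
\]
Now $\delta\Psi=\delta+Q$ and $m^2\,d\psi/ds=(1+\xi^2)v'$. As $\xi_1$ is arbitrary, \eqref{shapeest} follows for $s\le1$.

\smallskip
\noindent\textbf{3. The region $s\ge1$.}
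The modified equation \eqref{eqpsi} gives
\[
|(s^2\psi')'|\le CA^2s^2\Theta\le C(\delta^2s^{-2}+A^2s),
\]
with $C$ independent of $y_0$. By Step 2, $\psi(1)=2+o(1)$ and $\psi'(1)=-1+o(1)$. Thus $|s^2\psi'+1|\le o(1)+CA^2s^2$. A second integration gives $|\psi-\Psi|\le o(1)+CA^2s=o(1)$. This proves \eqref{shapeest} on $[0,s_1]$.

Fix $y_0$ so small that $Cy_0^2\le\frac12$. Since $m^2|\Psi'|\le1$, \eqref{shapeest} strictly improves \eqref{boot}. All unknowns are bounded while \eqref{boot} holds, so the solution reaches $s_0$. It depends continuously on the parameters, because the modified system is locally Lipschitz in the unknowns.

Finally, if $|Z(s_0)|\le M_0A$, then \eqref{large} gives $|Z|\le M_0/s+C_0\Theta\le M_1\Theta$ on $[1,s_0]$. The modification is then inactive.
\end{proof}

\begin{lemma}[Viscous resistance]\label{resist}
We have $\delta^3Z(s_0)=18\kappa_0(a^{-2}-a_*^{-2})+o(1)$.
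\end{lemma}

\begin{proof}
Fix $s>0$ and integrate \eqref{eqV}. On $s\le1$ we change variables to $\xi$ and use dominated convergence. The part $s\ge1$ contributes $O(\delta^3)$. Hence
\[
\delta^3s^2RV\to-\frac12\int_0^\infty\xi^3(Q^6)'\,d\xi=\frac{3\pi}{32}.
\]
By \eqref{shapeest}, $R\to\bar R=(1+1/s)^6$ and $\Sigma\to\bar\Sigma=-6/(s(1+s))$. Inserting these limits into \eqref{eqV} and \eqref{eqZ},
\[
\delta^3Z'\to-\frac{3\pi}{32}\,\frac{\bar R^{-4/3}}{s^2}\Big(L\bar\Sigma^2+\frac{8\nu}3\frac{\bar\Sigma}s\Big)
=-\frac{3\pi}{32}\Big(\frac{36Ls^4}{(1+s)^{10}}-\frac{16\nu s^4}{(1+s)^9}\Big).
\]
By \eqref{small} and \eqref{large}, $\delta^3|Z'|\lesssim\langle s\rangle^{-3}$. So we may integrate, and we obtain
\[
\delta^3\big(Z(s_0)-Z(0)\big)\to-\frac{3\pi}{32}\Big(\frac{36L}{630}-\frac{16\nu}{280}\Big)=-\frac{3\pi}{560}(L-\nu)=-\frac{18\kappa_0}{a_*^2}.
\]
Since $Z(0)=\Omega_0+O(\delta^2)$, the claim follows from \eqref{data}.
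\end{proof}

\begin{proof}[Proof of Proposition~\ref{propA}]
Let $\hat Z=Z(s_0)/A$, a continuous function on $\mathcal R$. Let $\mathcal R_0$ be the closed subset on which $|\hat Z|\le M_0$. For parameters in $\mathcal R_0$ we return to the variable $y$ and put
\[
\mathbf V(y)=A^{-1}y^2(S,U)=(s^2\Sigma,\ A^2s^2V).
\]
Fix $y_1\in(0,y_0)$. By \eqref{shapeest} and \eqref{large}, on $[y_1,y_0]$ we have
\[
R=1+o(1),\qquad Z/A=\hat Z+o(1),\qquad |\mathbf V(y)+(6,0)|\le Cy^2+o(1),
\]
with $C$ independent of $y_1$. Thus $S,U,Z,k$ are $O(A)$ there, and \eqref{ODE} gives
\[
\frac{d\mathbf V}{dy}=y\,\B\mathbf V+y^2\,\mathbf c(\hat Z,\hat k)+o(1).
\]
We solve this from $y_1$, and let first $\delta$ and then $y_1$ tend to zero. The result is
\[
\mathbf V(y_0)=e^{\B y_0^2/2}\Big[-(6,0)+\int_0^{y_0}y^2e^{-\B y^2/2}\,dy\ \mathbf c(\hat Z,\hat k)\Big]+o(1).
\]
We have $\int_0^\infty y^2e^{-\B y^2/2}dy=\sqrt{\pi/2}\,\B^{-3/2}$, and $\mathbf c$ is an invertible linear map. So by \eqref{G} and \eqref{stars}, the matching condition \eqref{match} is equivalent on $\mathcal R_0$ to
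\begin{equation}\label{PM}
(\hat Z-\hat Z_*,\ \hat k-\hat k_*)+E(a,\hat k)=0,
\end{equation}
where $E$ is continuous and $E=o(1)$.

Extend $E$ continuously to $\mathcal R$ with the same bound. By Lemma~\ref{resist}, the first component of the left side of \eqref{PM} is positive for $a=\frac12a_*$ and negative for $a=2a_*$. The second component has opposite signs on the other two sides of $\mathcal R$. The Poincar\'e--Miranda theorem gives a zero.

At this zero $\hat Z=\hat Z_*+o(1)$, so it lies in $\mathcal R_0$. The solution therefore satisfies \eqref{ODE} and \eqref{match}, and is a profile. Moreover $\hat k\to\hat k_*$, and $a\to a_*$ by Lemma~\ref{resist}. Hence $k=(a_*\hat k_*+o(1))\delta^{5/2}$.
\end{proof}

\subsection{Profiles near the Singular Steady State}
\begin{proposition}\label{propB}
Fix $\nu,\varepsilon>0$. There is a real analytic function $\mathfrak f(\alpha,\lambda_0)$ on $(0,\frac23)\times(-2\nu,\infty)$, with $\mathfrak f(\frac12,-\nu)\ne0$, that has the following property. If $\mathfrak f(\alpha,\lambda_0)\ne0$, then there are profiles with exponents $k_n<1/\theta$ and $k_n\to1/\theta$.
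\end{proposition}

\begin{proof}
Put
\[
\beta=1/\theta\in(1,3),\qquad \dd=\tfrac12(3-\beta)>0,\qquad c_*=\tfrac12\beta(4-\beta).
\]
On $\{w=0\}$, system \eqref{aut} has the equilibrium
\[
X^*_k=\Big(-\beta,\ \kappa_0c_*,\ \frac{b\beta-k}{2\dd}\Big).
\]
The equations for $(X_1,X_2)$ are closed on $\{w=0\}$. Their linearization at $X_k^*$ has the characteristic polynomial $x^2+2\dd x+4-\beta$. Its roots are $\mm=-\dd+i\omega$ and $\bar\mm$, with $\omega>0$. The third eigenvalue is $-2\dd$, with eigenvector $(0,0,1)$. None of these eigenvalues depends on $k$.

For $k=\beta$ we have $b=1$, and $X\equiv X^*_\beta$ solves \eqref{aut} for all $w$. This is the singular steady state. It is the outer solution with $\zeta_\infty=0$.

\smallskip
\noindent\textbf{1. Passage near the equilibrium.}
Near $X_\beta^*$ we have $2+\theta X_1\approx1$, so $w$ can serve as the independent variable. For $k$ near $\beta$, Lemma~\ref{basic}(i) gives a solution $X_k(w)$ that is analytic on $[0,1]$, with $X_k(0)=X^*_k$. No two of the three eigenvalues differ by an integer. By Lemma~\ref{basic}(ii) there is a linear change of variables $X-X_k(w)\mapsto N=(N_1,N_2)\in\mathbb C\times\R$, analytic in $w\in[0,1]$ and in the parameters, such that
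\[
w\frac{dN_1}{dw}=\mm N_1+O(|N|^2),\qquad w\frac{dN_2}{dw}=-2\dd N_2+O(|N|^2).
\]
We normalize $N_2$ by the eigenvector $(0,0,1)$.

Suppose that $|N(w_1)|=\iota$ is small at some $w_1\in(0,1)$. From $w\frac d{dw}|N|\le-\dd|N|+C|N|^2$ we get $|N(w)|\le2\iota(w_1/w)^\dd$ on $[w_1,1]$. Duhamel's formula then gives
\begin{equation}\label{pass}
N_1(1)=w_1^{-\mm}\big(N_1(w_1)+O(\iota^2)\big),\qquad |N_2(1)|\le Cw_1^{2\dd}(1+|\log w_1|).
\end{equation}

\smallskip
\noindent\textbf{2. Solutions regular at the origin.}
Take the solution of Lemma~\ref{origin} with $R(0)=\eta^{1/\theta}$ and $Z(0)=\eta^{-2}$. In the unknowns $\tilde R=R/R(0)$, $\tilde Z=\eta^2Z$, $S$ and $U$, system \eqref{ODE} is polynomial in $\eta$, and $w=\eta y^2\tilde R^\theta$. By the proof of Lemma~\ref{origin}, the solution depends continuously on $(\eta,k)$ up to $\eta=0$.

For $\eta=0$ the orbit lies in $\{w=0\}$. The function $f=\frac1{2\theta}\log\frac{X_2}{\kappa_0c_*}$ satisfies $\dot f=X_1+\beta$ and
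\[
\ddot f+2\dd\dot f+(\alpha-\tfrac12)\dot f^2+c_*(e^{2\theta f}-1)=0 .
\]
As $y\to0$ we have $f\to-\infty$ and $\dot f\to\beta$. Set
\[
\mathcal E=\tfrac12e^{(2\alpha-1)f}\dot f^2+G(f),\qquad G(f)=c_*\int_0^f\big(e^{x}-e^{(2\alpha-1)x}\big)dx .
\]
Then $\dot{\mathcal E}=-2\dd\,e^{(2\alpha-1)f}\dot f^2$. If $\alpha\le\frac12$, then $G(-\infty)=\infty$. If $\alpha>\frac12$, then $G(-\infty)$ is the limit of $\mathcal E$ as $y\to0$. In both cases $\mathcal E<G(-\infty)$ for $y>0$. Since $G(+\infty)=\infty$, the forward orbit is bounded, and LaSalle's principle gives $(f,\dot f)\to0$. The equation for $X_3$ is linear, so $X\to X_k^*$.

The estimates of Step 1 apply to this orbit, with $\tilde w=y^2\tilde R^\theta$ as the independent variable. They give $N_2=O(\tilde w^{-2\dd}\log\tilde w)$. On $\{w=0\}$, $N_1$ is a coordinate for the closed planar system, and our orbit is not the equilibrium. Hence $|N_1|\sim\tilde w^{-\dd}$. We can thus fix a large $y_1$ at which $\iota=|N|$ is as small as we like and $|N_1|\ge\iota/2$.

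For $(\eta,k)$ close to $(0,\beta)$ with $\eta>0$, we apply \eqref{pass} with $w_1=\eta y_1^2\tilde R(y_1)^\theta$. This gives a constant $n_0\ne0$ and a continuous function $E_1$ such that
\begin{equation}\label{spiral}
N_1(1)=n_0\,\eta^{-\mm}\big(1+E_1(\eta,k)\big),\qquad |E_1|\le\tfrac14,\qquad N_2(1)=o(\eta^{\dd}).
\end{equation}

\smallskip
\noindent\textbf{3. Nondegeneracy of the outer solutions.}
Let $N^\infty(\zeta_\infty,k)$ be the value of $N$ at $w=1$ for the outer solution. It vanishes at $(0,\beta)$. Define
\[
\mathfrak f(\alpha,\lambda_0)=\partial_{\zeta_\infty}N_2^\infty(0,\beta).
\]
This function is analytic by Lemmas~\ref{infty} and \ref{basic}.

Suppose that $\alpha=\frac12$ and $\lambda_0=-\nu$, so that $\beta=2$, $\dd=\frac12$ and $4\nu\alpha=2L$. Substitution shows that the linearization of \eqref{aut} at the singular state has the solution
\[
\tilde X=(0,\ w-2L,\ 1/w).
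\]
In the far-field variables it reads $\tilde Y=(0,2Lz)$, $\tilde\zeta=1-2Lz$. By Lemma~\ref{infty}, it is the derivative of the outer solution with respect to $\zeta_\infty$. Linearized solutions with vanishing $N_2$-component are $O(w^{-1/2})$ as $w\to0$, and this one is not. Therefore $\mathfrak f(\frac12,-\nu)\ne0$.

Next we show, for all parameters, that the differential of $N^\infty$ at $(0,\beta)$ is injective. Let $(\zeta_1,k_1)$ be in its kernel. The corresponding variation $\tilde X$ of the outer solution then equals $k_1\partial_kX_k$, so it is analytic at $w=0$. The linearized system has no other finite singular point, so $\tilde X$ is entire.

On the singular state $Y$ and $\zeta$ are $O(z)$. Hence, for complex $w$ with $|w|\ge1$, \eqref{farsys} gives
\[
\frac d{dw}(\tilde Y,\tilde\zeta)=(2\B\tilde Y,0)+O\big(|w|^{-1}(|\tilde Y|+|\tilde\zeta|+|k_1|)\big).
\]
By Gr\"onwall's inequality, $\tilde X_1=\tilde Y_1-k_1/2$ has exponential type. It also grows at most polynomially on the rays $\arg w=\pm\vartheta$ if $\vartheta<\pi$ is close to $\pi$, because $e^{2\B w}$ is bounded on these rays. On the positive axis it tends to $-k_1/2$. The three rays cut the plane into sectors of opening less than $\pi$. By the Phragm\'en--Lindel\"of principle, $\tilde X_1$ is a polynomial, and hence a constant. Since $\tilde X_1(0)=0$, we get $k_1=0$. Then $\tilde X=0$ and $\zeta_1=0$.

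\smallskip
\noindent\textbf{4. Matching.}
Assume $\mathfrak f\ne0$. We solve $N_2^\infty(\zeta_\infty,k)=N_2(1)$ for $\zeta_\infty$ by the implicit function theorem. Then $N_1^\infty=\Xi(k,N_2(1))$ with $\Xi$ analytic. By the injectivity just proved,
\[
\Xi(k,0)=c_1(\beta-k)\big(1+O(\beta-k)\big),\qquad c_1\ne0 .
\]
By \eqref{spiral}, the remaining condition $N_1(1)=N_1^\infty$ can be written, for small positive $\eta$ and $\beta-k$, as
\[
\eta^{\dd-i\omega}=(\beta-k)\,e^{E_2(\eta,k)},
\]
with $E_2$ continuous and bounded. It suffices to solve, for some integer $n$,
\[
\log\eta=-\frac{2\pi n+\operatorname{Im}E_2}\omega,\qquad \log(\beta-k)=-\dd\,\frac{2\pi n+\operatorname{Im}E_2}\omega-\operatorname{Re}E_2 .
\]
This is a fixed point problem for $(\log\eta,\log(\beta-k))$ on a closed disc of fixed radius centered at $-\frac{2\pi n}\omega(1,\dd)$. For large $n$ the disc lies in the domain of $E_2$, and Brouwer's theorem gives a solution. Each solution is a profile with $k_n<\beta$, and $k_n\to\beta$.
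\end{proof}

\section{Nonlinear Stability Analysis via Energy Methods}
In this section $0<\alpha<1$, $\gamma\ge1$, and $(R,U)$ is any profile with $0<k<1/(\gamma-\alpha)$. Then
\[
\tfrac12<b<1,\qquad \varpi_0:=\frac{1-(\gamma-\alpha)k}b>0 .
\]
We fix an integer $K\ge4$ and translate time so that the singularity occurs at $t=0$.

\subsection{Perturbation Equations and Weighted Norms}
Let $(\sigma_s,u_s)$ be the self-similar solution \eqref{ansatz}, with $\sigma_s$ the logarithm of its density. By \eqref{far} it is smooth on $\{t\le0\}\setminus\{(0,0)\}$. Let $0\le\chi\le1$ be a smooth radial cutoff, equal to $1$ for $|x|\le\frac12$ and to $0$ for $|x|\ge1$. For $-T\le t<0$, with $T\le1$, put
\[
\bar\sigma=\chi\sigma_s+(1-\chi)\log\rho_*,\qquad \bar u=\chi u_s,\qquad D=e^{-\theta\bar\sigma},
\]
\[
\ell=\big(|t|^{2b}+\chi|x|^2+1-\chi\big)^{1/2},\qquad h=\ell^{-1/b}.
\]
Thus $\ell$ is the local length scale and $1/h$ is the local time scale. We also use the \emph{untruncated case}, in which $\chi\equiv1$ and $T$ is arbitrary. In both cases homogeneity gives, for all $j\ge0$,
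\begin{equation}\label{bg}
D\sim\ell^2h,\qquad \ell|\nabla^{j+1}\bar\sigma|+\frac{|\nabla^j\partial_t\bar\sigma|}h+\frac{|\nabla^j\bar u|}{\ell h}+\frac{|\nabla^j\ell|}{\ell}\le C_j\ell^{-j}.
\end{equation}

Write $\sigma=\bar\sigma+\tilde\sigma$, $u=\bar u+D\tilde u$ and $W=(\tilde\sigma,\tilde u)$. For any such pair set
\[
|W|_j^2=\tilde\sigma^2+\sum_{i=0}^j\ell^{2i+2}\big(|\nabla^{i+1}\tilde\sigma|^2+|\nabla^i\tilde u|^2\big).
\]
System \eqref{log} becomes
\begin{equation}\label{pert}
\partial_tW=\mathcal AW+\mathcal F(W),\qquad \mathcal F(W)=\mathcal F_c+\mathcal F_p(W)+\mathcal N(W).
\end{equation}
Here $\mathcal AW$ and $\mathcal N(W)$ are the linear and the nonlinear terms of the pressureless system. The cutoff error $\mathcal F_c$ is smooth up to $t=0$ and is supported in $\frac12\le|x|\le1$. The pressure term is
\[
\mathcal F_p(W)=\big(0,\ -D^{-1}e^{(\gamma-1)(\bar\sigma+\tilde\sigma)}\nabla(\bar\sigma+\tilde\sigma)\big).
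\]
By \eqref{bg},
\begin{equation}\label{Aop}
\mathcal AW=D\big(-\diver\tilde u,\ \mathbb L\tilde u+\kappa_0\nabla\Delta\tilde\sigma\big)+\mathcal A_1W,\qquad |\mathcal A_1W|_j\le C_jh|W|_{j+1}.
\end{equation}

For $\varpi\in[0,1]$ we use the norms
\[
\|W(t)\|_\varpi^2=\int\ell^{-2\varpi-3}|W|_K^2\,dx,\qquad \|F\|_{\YY}^2=\iint\ell^{-2\varpi-3}h^{-1}|F|_{K-1}^2\,dx\,dt,
\]
\[
\|W\|_{\XX}^2=\sup_t\|W(t)\|_\varpi^2+\iint\ell^{-2\varpi-3}h\,|W|_{K+1}^2\,dx\,dt .
\]
Sobolev's inequality on balls of radius comparable to $\ell$ gives
\begin{equation}\label{sob}
|W|_{K-2}\le C\ell^\varpi\|W\|_{\XX}.
\end{equation}

\subsection{The Damped Linear System}
From now on $y=x/|t|^b\in\R^3$.

\begin{lemma}\label{damped}
There is a radial function $0\le n\in C_c^\infty(\R^3)$ such that, with $J=h\,n(y)$, the problem
\begin{equation}\label{dampedeq}
\partial_tW=\mathcal AW-JW+F,\qquad W(-T)=W_0,
\end{equation}
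has a unique solution in $\XX$, and $\|W\|_{\XX}\le C(\|W_0\|_\varpi+\|F\|_{\YY})$. This holds for small $T$ in the truncated case and for all $T$ in the untruncated case. The constant $C$ is independent of $T$ and of $\varpi\in[0,1]$.
\end{lemma}

\begin{proof}
\textbf{1. The principal part.}
For a multi-index $\mathbf i$ let $\mathbf p=\partial^{\mathbf i}\nabla\tilde\sigma$ and $\mathbf v=\partial^{\mathbf i}\tilde u$. Up to lower-order terms,
\[
\partial_t\mathbf p=-D\nabla\diver\mathbf v,\qquad \partial_t\mathbf v=D(\mathbb L\mathbf v+\kappa_0\nabla\diver\mathbf p),
\]
and $\nabla\diver\mathbf p=\Delta\mathbf p$. Let $\mathcal Q_{\mathbf i}=\kappa_0|\mathbf p|^2+2\iota_1\mathbf p\cdot\mathbf v+|\mathbf v|^2$. We compute $\frac1{2D}\partial_t\mathcal Q_{\mathbf i}$ and integrate by parts once in each term.

The two terms that contain $\kappa_0$ but not $\iota_1$ cancel. The term $\mathbf v\cdot\mathbb L\mathbf v$ gives at most $-\min\{\nu,L\}|\nabla\mathbf v|^2$; if $\nu+\lambda_0<0$, we first write $\nabla\diver\mathbf v=\diver(\nabla\mathbf v)^\top$. The remaining terms give at most
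\[
\iota_1\big(-\kappa_0|\nabla\mathbf p|^2+C|\nabla\mathbf p||\nabla\mathbf v|+C|\nabla\mathbf v|^2\big).
\]
Fix $\iota_1>0$ so small that $\mathcal Q_{\mathbf i}$ is positive definite and the total is at most $-c(|\nabla\mathbf p|^2+|\nabla\mathbf v|^2)$.

\smallskip
\noindent\textbf{2. The damping.}
Put
\[
\mathfrak e=\tilde\sigma^2+\sum_{|\mathbf i|\le K}(\iota_2\ell^2)^{|\mathbf i|+1}\mathcal Q_{\mathbf i}.
\]
We shall choose $n$ with $\ell^i|\nabla_x^in|\le1$ for $1\le i\le K+1$. Then $\ell^i|\nabla^iJ|\le Ch(n+1)$, with $C$ independent of $n$. Each commutator with $J$ lowers the order of a derivative of $W$. Hence $-JW$ contributes at most
\[
-2J\mathfrak e+C\iota_2^{1/2}h(n+1)\mathfrak e
\]
to $\partial_t\mathfrak e$. Fix $\iota_2>0$ so small that this is at most $h(1-n)\mathfrak e$. From now on $\mathfrak e\sim|W|_K^2$.

\smallskip
\noindent\textbf{3. The weight.}
Let $g=|t|h\in(0,1]$ and $\phi=\ell^{-2\varpi-3}e^{\Gamma g}$. We have
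\[
\partial_tg=-h(1-g^{2b}),\qquad |\partial_t\log\ell|=bh\,g^{2b-1}\le h,\qquad \ell|\nabla\log\phi|\le C(1+\Gamma g).
\]
We differentiate $\int\phi\,\mathfrak e\,dx$ in time. Consider the lower-order terms in \eqref{Aop}, the commutators with $D$, and the terms in which a derivative falls on a weight. They are bounded by
\[
C\int\phi h(1+\Gamma g)|W|_K|W|_{K+1}.
\]
After one integration by parts at top order, the forcing contributes at most
\[
C\int\phi|F|_{K-1}\big(|W|_{K+1}+\Gamma g|W|_K\big).
\]
Young's inequality then gives
\begin{multline*}
\frac d{dt}\int\phi\,\mathfrak e+c\int\phi h|W|_{K+1}^2\\
\le\int\phi h\,\mathfrak e\,\big[C_1(1+\Gamma^2g^2)-\Gamma(1-g^{2b})-n\big]+C\int\phi h^{-1}|F|_{K-1}^2,
\end{multline*}
where $C_1\ge1$ is independent of $\Gamma$ and $n$.

Take $\Gamma=4C_1$. Where $g\le1/\Gamma$, the bracket is at most $2C_1-\Gamma/2=0$. Where $\chi=1$ we have $g=\langle y\rangle^{-1/b}$, and elsewhere $g\le CT$. So for small $T$, or in the untruncated case, the set $\{g>1/\Gamma\}$ is a fixed ball in $y$. Let $n=C_1(1+\Gamma^2)$ on this ball. Outside it, let $n$ decrease to zero as a function of $\log\langle y\rangle$, slowly enough to meet the condition of Step 2. The bracket is now nonpositive everywhere, and the estimate follows.

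On compact time intervals the weights at different times are equivalent, and the computation above is a G\aa rding inequality. Existence and uniqueness follow from Lions' theorem \cite[Chapter~3]{LM}.
\end{proof}

\subsection{Control of the Unstable Component}
\begin{proposition}\label{linear}
There is $\varpi\in(0,\varpi_0)$ with the following property. For small $T$ there are a finite-dimensional space $\mathbb E\subset H^{K+1}\times H^K$ and a linear map $\mathcal S:(W_0,F)\mapsto W$ such that, in the truncated case,
\[
\partial_tW=\mathcal AW+F,\qquad W(-T)-W_0\in\mathbb E,\qquad \|W\|_{\XX}\le C(\|W_0\|_\varpi+\|F\|_{\YY}).
\]
The constant $C$ is independent of $T$, and $\mathcal S$ commutes with the action of $O(3)$.
\end{proposition}

\begin{proof}
\textbf{1. The untruncated problem.}
Let $\tau=-\log|t|$. We rescale unknowns by $\widehat W=(\tilde\sigma,|t|^b\tilde u)$ and forcing terms by $\widehat F=(|t|F_1,|t|^{1+b}F_2)$. In the variables $(\tau,y)$ the untruncated equation \eqref{dampedeq} is autonomous, and the damping is $\widehat J=\langle y\rangle^{-1/b}n(y)$.

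Let $\mathcal H^j$ be the space of pairs in $H^{j+1}\times H^j$ that are supported in a fixed closed ball containing $\operatorname{supp}n$. For $f\in\mathcal H^K$, solve the homogeneous damped equation with data $f$ at $\tau=0$, and set $M(\tau)f=\widehat J\,\widehat W(\tau)$. Lemma~\ref{damped} with $\varpi=1$, together with the equation, gives
\[
\int_0^\infty e^{2b\tau}\big(\|M(\tau)f\|_{\mathcal H^{K+1}}^2+\|\partial_\tau M(\tau)f\|_{\mathcal H^{K-1}}^2\big)d\tau\le C\|f\|_{\mathcal H^K}^2 .
\]
Hence $\mathcal M(\varsigma)=\int_0^\infty e^{\varsigma\tau}M(\tau)\,d\tau$ is holomorphic for $\operatorname{Re}\varsigma<b$ and compact on $\mathcal H^K$. For $\operatorname{Re}\varsigma\le b/2$ it maps $\mathcal H^K$ to $\mathcal H^{K+1}$ with norm $O(1)$, and to $\mathcal H^{K-1}$ with norm $O(|\varsigma|^{-1})$. By interpolation, its norm on $\mathcal H^K$ is $O(|\varsigma|^{-1/2})$.

By the analytic Fredholm theorem, $(I-\mathcal M)^{-1}$ has finitely many poles in this half-plane, with principal parts of finite rank, and it is bounded away from them. Fix $0<\varpi<\min\{\frac12,\varpi_0\}$ such that no pole lies on the line $\operatorname{Re}\varsigma=\varpi b$.

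Let $\widehat F_0\in e^{-\varpi b\tau}L^2(\R;\mathcal H^K)$ vanish for $\tau<\tau_0:=-\log T$. By Plancherel's theorem, the equation
\[
\widehat F_1-M*\widehat F_1=\widehat F_0
\]
has a unique solution in the same weighted space, with a bound independent of $T$. This space embeds in $\YY$, taken over $t\in(-\infty,0)$. Let $W_2$ solve the untruncated equation \eqref{dampedeq} with forcing $F_1$ and zero data at $t=-\infty$. It exists because the constant in Lemma~\ref{damped} is uniform in $T$. By Duhamel's formula, $\widehat J\,\widehat W_2=M*\widehat F_1$. Thus
\begin{equation}\label{W2}
\partial_tW_2=\mathcal AW_2+F_0,\qquad \|W_2\|_{\XX}\le C\|e^{\varpi b\tau}\widehat F_0\|_{L^2(\R;\mathcal H^K)} .
\end{equation}

The transform $\int e^{\varsigma(\tau-\tau_0)}\widehat F_0\,d\tau$ belongs to the Hardy space of $\{\operatorname{Re}\varsigma<\varpi b\}$. The transform of $\widehat F_1$ is obtained from it by applying $(I-\mathcal M)^{-1}$. It belongs to the same Hardy space once its principal parts at the poles are subtracted. So the restriction of $\widehat F_1$ to $\tau<\tau_0$ lies in a finite-dimensional space of exponential polynomials that is independent of $F_0$. Consequently $W_2(-T)$ lies in a finite-dimensional space $\mathbb E_0$.

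\smallskip
\noindent\textbf{2. The truncated problem.}
Given $(W_0,F)$, let $W_1$ solve the truncated problem \eqref{dampedeq}. For small $T$, the function $F_0=JW_1$ is supported in $|x|\le\frac14$. Extend it by zero to $t<-T$. The right side of the estimate in \eqref{W2} is then at most $C\|W_1\|_{\XX}$.

Put $\chi_0=\chi(2x)$, $W=W_1+\chi_0W_2$ and $\mathbb E=\chi_0\mathbb E_0$. The truncated and untruncated operators agree on $\operatorname{supp}\chi_0$. Hence
\[
\partial_tW-\mathcal AW=F+\mathcal T(W_0,F),\qquad \mathcal T(W_0,F)=-[\mathcal A,\chi_0]W_2 .
\]
The commutator is supported where $\ell\sim1$, and it satisfies $|\mathcal T|_{K-1}\le C|W_2|_K$. Therefore
\[
\|\mathcal T(W_0,F)\|_{\YY}\le C\sqrt T\,\big(\|W_0\|_\varpi+\|F\|_{\YY}\big).
\]
For small $T$ we solve $F'+\mathcal T(W_0,F')=F$ by a Neumann series, and apply the construction to $(W_0,F')$. Every step commutes with $O(3)$.
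\end{proof}

\subsection{The Nonlinear Problem}
\begin{proposition}\label{nonlinear}
Let $T$ and $\|W_0\|_\varpi$ be small. Then \eqref{pert} has a solution on $[-T,0)$ with $\|W\|_{\XX}\le1$ and $W(-T)=W_0+\Phi(W_0)$, where $\Phi$ is a Lipschitz map into $\mathbb E$. The solution is radial if $W_0=0$. The smallness conditions are unchanged if $P$ is replaced by $r^2P$ with $0<r\le1$.
\end{proposition}

\begin{proof}
Let $\|W\|_{\XX},\|W'\|_{\XX}\le\iota\le1$. We estimate the three parts of $\mathcal F$.

\smallskip
\noindent\textbf{1. The cutoff error.} Since $\mathcal F_c$ is smooth and supported where $\ell\sim1$, we have $\|\mathcal F_c\|_{\YY}\le C\sqrt T$.

\smallskip
\noindent\textbf{2. The pressure.}
We have $D^{-1}e^{(\gamma-1)\bar\sigma}\sim h\ell^{\varpi_0}$, because $2-2b-(\gamma-1)k=b\varpi_0$. Thus
\[
\|\mathcal F_p(0)\|_{\YY}^2\le C\int_{-T}^0\int_{|x|\le1}\ell^{2(\varpi_0-\varpi)-3}h\,dx\,dt .
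\]
Within this region, the set $\{\ell\sim2^{-j}\}$ has measure $O(2^{-j(3+1/b)})$. So the integral converges, and it tends to zero with $T$. Moreover,
\[
\sup_xh\ell^{2\varpi_0}\le C(1+|t|^{2b\varpi_0-1})
\]
is integrable in $t$. With \eqref{sob} this gives
\[
\|\mathcal F_p(W)-\mathcal F_p(W')\|_{\YY}\le C(T^{1/2}+T^{b\varpi_0})\|W-W'\|_{\XX}.
\]

\smallskip
\noindent\textbf{3. The nonlinear terms.}
Assign order $j$ to $\nabla^j\tilde\sigma$ and order $j+1$ to $\nabla^j\tilde u$. By \eqref{bg}, each term of $|\mathcal N(W)|_{K-1}$ is bounded by $Ch$ times a product of at least two such factors. Each factor is weighted by $\ell$ to the power of its order, and the total order is at most $K+2$. Since $K\ge4$, all factors but one have order at most $K-1$ and are bounded by \eqref{sob}. The remaining factor is bounded by $|W|_{K+1}$. The same argument applies to differences, so
\[
\|\mathcal N(W)-\mathcal N(W')\|_{\YY}\le C\iota\|W-W'\|_{\XX}.
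\]

Choose $\iota$ small, and then $T$ and $\|W_0\|_\varpi$ small. The map $W\mapsto\mathcal S(W_0,\mathcal F(W))$ is then a contraction of the ball of radius $\iota$ in $\XX$. Its fixed point is Lipschitz in $W_0$, and is $O(3)$-invariant if $W_0=0$. A factor $r^2\le1$ in $\mathcal F_p$ does not affect the estimates.
\end{proof}

Letting $W_0$ range over a closed complement of $\mathbb E$, we obtain a Lipschitz graph of initial data of finite codimension.

\section{Proof of the Blowup}
\subsection{Proof of Theorem \ref{main}}
\begin{proof}
\textbf{Case 1: condition $(\mathrm P_1)$.} By Proposition~\ref{propA}, we can choose $\alpha_0$ so that for $\alpha_0<\alpha<\frac23$ there is a profile with $0<k<1/\gamma$.

\smallskip
\noindent\textbf{Case 2: condition $(\mathrm P_2)$.} Let $\mathcal J$ be the zero set of $\alpha\mapsto\mathfrak f(\alpha,2\nu(\alpha-1))$. This function is analytic and does not vanish at $\frac12$, so $\mathcal J$ has no accumulation point in $(0,\frac23)$. For $\alpha\notin\mathcal J$, let $\mathcal J_\alpha$ be the zero set of $\mathfrak f(\alpha,\cdot)$. It omits the value \eqref{BD}, and hence has no accumulation point in $(-2\nu,\infty)$. Proposition~\ref{propB} gives a profile with $0<k<1/(1-\alpha)$. We set $\gamma_0=\alpha+1/k>1$.

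\smallskip
In both cases $0<k<1/(\gamma-\alpha)$, so Proposition~\ref{nonlinear} applies. For each of its solutions, \eqref{bg} and \eqref{sob} give
\[
\rho=e^{\bar\sigma}\big(1+O(\ell^\varpi)\big)\sim\ell^{-k/b},\qquad |u-\bar u|\le C\ell^{1-1/b+\varpi},\qquad |\bar u|\le C\ell^{1-1/b}.
\]
We have $|t|^b\le\ell\le C$, and $\ell=|t|^b\langle y\rangle$ for $|x|\le\frac12$. This proves \eqref{conv}, and all of \eqref{rates} except the lower bound for $u$. That bound follows from \eqref{conv}, because $\diver U(0)=-k\ne0$.

It remains to obtain smooth data. On compact subintervals of $[-T,0)$ the density is bounded above and below, and
\[
(\sigma-\log\rho_*,u)\in C_t(H^{K+1}\times H^K)\cap L^2_t(H^{K+2}\times H^{K+1}).
\]
Step 1 of the proof of Lemma~\ref{damped}, with $D=\rho^{-\theta}$ and without weights, is a uniformly parabolic energy estimate for \eqref{log}. Applied to differences, it gives uniqueness in this class. Applied to difference quotients, it propagates the additional derivative that the solution has at almost every time. Iterating, the solution lies in $H^\infty$ for $t>-T$. We take $W_0=0$, use the solution at $t=-T/2$ as initial data, and translate time.
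\end{proof}

\subsection{Proof of Corollary \ref{cor}}
\begin{proof}
Since $\lambda_0\ge-\frac23\nu>-\nu$, we are in regime $(\mathrm P_1)$. The time derivative of the energy is
\[
-\int_{\R^3}\rho^\alpha\big(2\nu|\mathbf Du|^2+\lambda_0(\diver u)^2\big)dx\le0 .
\]
Let $(\rho,u)$ be the solution constructed above for the pressure $r^2P$. By Proposition~\ref{nonlinear}, its data are bounded uniformly in $r\in(0,1]$. The pair $(\rho,r^{-1}u)(t/r^2,x/r)$ solves \eqref{NSK} with pressure $P$. It satisfies \eqref{rates} with blowup time $r^2T$, and its initial energy is $O(r)$.
\end{proof}

\section{Appendix}
\subsection{Basic Lemmas}
We use the theorems of Briot--Bouquet and Frobenius in the following form; see \cite{Hi,CL}.

\begin{lemma}\label{basic}
Let all data depend analytically on finitely many parameters.
\begin{enumerate}
\item[(i)] Let $\mathbf F$ be analytic with $\mathbf F(0,X_0)=0$, and suppose that no eigenvalue of $\partial_X\mathbf F(0,X_0)$ is a positive integer. Then $wX'=\mathbf F(w,X)$ has a unique solution that is analytic near $w=0$ and satisfies $X(0)=X_0$.
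\item[(ii)] Let the matrix $\mathsf M(w)$ be analytic on $[0,1]$, and suppose that no two eigenvalues of $\mathsf M(0)$ differ by a nonzero integer. Then there is a unique invertible analytic matrix $\mathsf P(w)$ with $\mathsf P(0)=\mathbb I$ such that $X=\mathsf PN$ turns $wX'=\mathsf M(w)X$ into $wN'=\mathsf M(0)N$.
\end{enumerate}
The solution in (i) and the matrix in (ii) are jointly analytic in $w$ and the parameters.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{origin}]
Let $x=y^2$, $\hat S=S/y$, $\hat U=U/y$ and $q=-k-x(\hat U+b)\hat S$. Then \eqref{ODE} reads
\begin{align*}
2xR_x&=xR\hat S,\qquad 2x\hat U_x=q-3\hat U,\\
2xZ_x&=x\big[R^{-\theta}\hat S(Lq-4\nu\alpha\hat U)+\theta k\hat U\big],\\
2x\hat S_x&=-3\hat S-(\alpha-\tfrac12)x\hat S^2-\kappa_0^{-1}R^{2\theta}\big[Z+LR^{-\theta}q-x(\tfrac12\hat U^2+b\hat U)\big].
\end{align*}
The vanishing of the right sides at $x=0$ determines $\hat U(0)$ and $\hat S(0)$. The relevant eigenvalues are $0,0,-\frac32,-\frac32$, so Lemma~\ref{basic}(i) applies.
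\end{proof}

\subsection{Existence of the Outer Solutions}
\begin{proof}[Proof of Lemma~\ref{infty}]
Put $Y=z\bar Y$. With $z$ as the independent variable, \eqref{farsys} becomes
\[
z^2\frac{dY}{dz}=-2b^2\B Y+z\bar H_1(z,\zeta,\bar Y),\qquad \frac{d\zeta}{dz}=\bar H_2(z,\zeta,\bar Y).
\]
The functions $\bar H_i$ are analytic for bounded $(\zeta,\bar Y)$ and small $z$, and $\bar H_1(0,\zeta,\bar Y)$ does not depend on $\bar Y$. The solutions in question are exactly the bounded solutions of
\[
\bar Y(z)=\frac1z\int_0^ze^{2b^2\B(1/z-1/z')}\,\bar H_1\,\frac{dz'}{z'},\qquad \zeta(z)=\zeta_\infty+\int_0^z\bar H_2\,dz' .
\]
We have $\int_0^ze^{c(1/z-1/z')}\,dz'/z'\le z/c$ for $c>0$. So the right sides preserve the set $\{|\bar Y|\le C_2,\ |\zeta-\zeta_\infty|\le1\}$ if $C_2$ is large and $z_1$ is then small. They define a contraction for the norm $z_1^{1/2}\sup|\bar Y|+\sup|\zeta|$. These estimates are uniform for complex parameters near given real ones, which gives analytic dependence. They apply to the linearized system as well.

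To prove smoothness at $z=0$, multiply the vector field \eqref{farsys} by $z$. The new field is polynomial and vanishes on the line $\{z=0,\ Y=0\}$. Our orbit converges in forward time to the point of this line with $\zeta=\zeta_\infty$. At that point the $Y$-plane is the unstable subspace, and the other two eigenvalues are zero.

By the center manifold theorem \cite{Va}, for every $j$ there is a local $C^j$ manifold $Y=\mathcal Y(z,\zeta)$ that contains all orbits staying near this point in forward time. In particular $\mathcal Y(0,\zeta)=0$, so $\mathcal Y/z$ is $C^{j-1}$. The equation $d\zeta/dz=\bar H_2(z,\zeta,\mathcal Y/z)$ shows that $\zeta$ and $Y$ are $C^j$ up to $z=0$. Since $j$ is arbitrary, they are smooth.

Finally, the first equation of \eqref{farsys} gives $y^{-1/b}=ze^{\Upsilon(z)}$ with $\Upsilon$ smooth. Hence $zy^{1/b}$ is a smooth positive function of $y^{-1/b}$. Since $R=(y^2z)^{-1/\theta}$ and $U=yz(Y_2+\zeta/b)$, we obtain \eqref{far}.
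\end{proof}

\end{document}
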